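\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{mainthm}{Theorem \ref{Main}}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\title{Cliques of high vertices in critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a noncomplete vertex critical graph with $\chi(G)\ge\Delta(G)+1-p$. We show that if $\chi(G)\ge 2p+4$, then $G$ has a clique of $\chi(G)-p-o(p)$ vertices, each of degree at least $\chi(G)$. A theorem of Rabern gives such a clique of about $\chi(G)/(p+1)$ vertices. Our bound is optimal up to the term $o(p)$, and the threshold $2p+4$ is exactly optimal.
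\end{abstract}
\maketitle

\section{Introduction}
Graphs are finite and simple. We put $[q]=\{1,\dots,q\}$ and write $d_A(v)$ for the number of neighbors of $v$ in $A$. A graph is \emph{vertex critical} if deleting any vertex lowers its chromatic number. The vertices of degree at least $\chi(G)$ induce a subgraph $\HH(G)$.

Let $G$ be vertex critical and not complete. Brooks' theorem \cite{Brooks} says that $\HH(G)$ has a vertex when $\chi(G)\ge4$. Kierstead and Kostochka \cite{KK} showed that it has an edge when $\chi(G)\ge\Delta(G)\ge7$. Larger cliques were found by Kostochka, Rabern and Stiebitz \cite{KRS}, whose results are contained in the following.

\begin{thm}[Rabern \cite{Rabern} 2012]\label{Old}
Let $p\in\IN$ and let $G\ne O_5$ be a noncomplete vertex critical graph with $\chi(G)\ge\Delta(G)+1-p\ge4$. Then $\omega(\HH(G))>\frac{\chi(G)+1}{p+1}-2$.
\end{thm}

To obtain $O_n$, split a vertex of $K_n$ into two nonadjacent vertices that share its edges as evenly as possible, and join both to a new $K_{n-2}$.

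More is now known for small $p$. For $p=1$, Cranston and Rabern \cite{CR} proved $\omega(\HH(G))\ge\chi(G)-5$. By Wang's recent proof of the Borodin--Kostochka conjecture \cite{Wang}, this case does not occur at all when $\Delta(G)\ge9$. Molloy and Reed described the critical graphs for $p$ up to about $\sqrt{\Delta(G)}$. We quote a special case.

\begin{thm}[Molloy and Reed \cite{MR} 2014]\label{MRthm}
Fix $p$. If $\Delta(G)$ is large enough and $\chi(G)\ge\Delta(G)+1-p$, then some closed neighborhood in $G$ has chromatic number $\chi(G)$.
\end{thm}

For general $p$, Reed's conjecture \cite{Reed98} predicts $\omega(G)\ge\chi(G)-p-1$. The bound of Hurley, de Joannis de Verclos and Kang \cite{HJK} gives $\omega(G)\ge\chi(G)-7.5p-O(1)$. Neither says anything about the degrees of the vertices in the clique. Our main result is the following.

\begin{mainthm}
For every $\eps>0$ there is $C$ such that the following holds for all $p\in\IN$. If $G$ is a noncomplete vertex critical graph with $\chi(G)\ge\Delta(G)+1-p$ and $\chi(G)\ge2p+4$, then
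\[\omega(\HH(G))\ge\chi(G)-(1+\eps)p-C.\]
\end{mainthm}

The coefficient of $p$ cannot be less than $1$. Moreover, $O_{2p+3}$ has $\chi=\Delta+1-p$ and $\omega(\HH)=1$. So the least possible value of $\omega(\HH)$ jumps from $1$ to $p+o(p)$ as $\chi$ passes from $2p+3$ to $2p+4$; see Corollary \ref{Sharp}. Theorem \ref{Main} implies Theorem \ref{Old} once $\chi(G)$ exceeds an absolute constant. We do not compute $C$, and we obtain nothing new for small $\chi(G)$.

Section 2 proves a result on partial colorings by moving uncolored vertices, an idea that goes back to Catlin \cite{Catlin} and Mozhan \cite{Mozhan}. Section 3 deals with cliques containing many vertices of small degree. As in \cite{Rabern,Reed99}, we color such a clique by giving one color to two neighbors of one of its vertices. The difficulty is to do this for all the cliques at once. Section 4 derives the coloring results.

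\section{Spreading}
Throughout, $q$ is a large integer, $\lambda=\lceil\log^2q\rceil$, and asymptotic notation refers to $q\to\infty$. We begin with a form of the local lemma, proved by the counting method of Rosenfeld \cite{Rosenfeld}.

Let $\xi_1,\dots,\xi_n$ be independent random variables with finite ranges. Suppose that certain pairs of values of distinct variables are declared to \emph{conflict}. A \emph{load} is a sum $X=\sum_iX_i$, where $X_i\in[0,1]$ is determined by $\xi_i$.

\begin{lem}\label{Choice}
Fix $0<\theta\le1/10$ and let $q$ be large. Suppose that $\sum_{j\ne i}\Pr(\xi_i,\xi_j\text{ conflict})\le\theta/2$ for each $i$. Take a finite family of loads such that each value of each variable contributes to at most $q^2$ of them. Then some outcome has no conflict and satisfies $X\le(1+3\theta)\E X+2\lambda$ for every load $X$ in the family.
\end{lem}
\begin{proof}
Call $J\subseteq[n]$ \emph{valid} if its variables have no conflict and their total contribution to each load obeys the stated bound. Let $P_J$ be the probability of this. We prove $P_J\ge(1-\theta)P_{J-i}$ for $i\in J$ by induction on $|J|$. The induction hypothesis gives $P_{J-i-I}\le(1-\theta)^{-|I|}P_{J-i}$ for $I\subseteq J-i$. Hence the probability that $J-i$ is valid and $\xi_i$ conflicts with one of its variables is at most $\frac{\theta}{2(1-\theta)}P_{J-i}$.

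Suppose $J-i$ is valid and $J$ violates the bound for $X$. Put $t=(1+3\theta)\E X$. Then $X_i>0$ and $\sum_{j\in J-i}X_j\ge t+\lambda$. So $\sum_I\prod_{j\in I}X_j\ge t^\lambda/\lambda!$, where $I$ runs over the $\lambda$-subsets of $J-i$. By independence, this event has probability at most
\[\frac{\lambda!}{t^\lambda}\Pr(X_i>0)\sum_IP_{J-i-I}\prod_{j\in I}\E X_j\le\frac{\Pr(X_i>0)\,P_{J-i}}{((1+3\theta)(1-\theta))^{\lambda}}.\]
The sum over all loads is at most $q^2(1+\theta)^{-\lambda}P_{J-i}=o(P_{J-i})$. This completes the induction, so $P_{[n]}>0$.
\end{proof}

A proper partial coloring from lists $L$ is \emph{maximum} if it colors as many vertices as possible. Its uncolored vertices are \emph{holes}.

\begin{thm}\label{Spread}
Fix $\eps,\eta>0$ and let $q$ be large. Let $F$ be a graph with $\Delta(F)\le2q$ and lists $L(v)\subseteq[q]$, and let $s\ge\omega(F)+\eps q$. Suppose that in every maximum partial $L$-coloring, for every hole $v$, at least $s$ colors of $L(v)$ appear exactly once on $N(v)$. Then some maximum partial $L$-coloring has at most $\eta q$ holes in each closed neighborhood.
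\end{thm}
\begin{proof}
Choose a maximum partial $L$-coloring $\phi$ minimizing the largest number $D$ of holes in a closed neighborhood, and suppose $D>\eta q$. Then $\eps q\le s\le q$. Put $\omega=\omega(F)$ and fix $m\ge1$ with $(1-\eps)^m\le\eta/5$.

A \emph{chain} of length $n$ is a path $u_0\cdots u_n$ such that $u_0$ is a hole, the colors $c_i=\phi(u_i)$ for $i\in[n]$ are distinct, $c_i\in L(u_{i-1})$, and $u_i$ is the only neighbor of $u_{i-1}$ with color $c_i$. To \emph{shift} it, give $c_i$ to $u_{i-1}$ for each $i$ and uncolor $u_n$. The result is again maximum, and only $n$ color classes have changed. So every chain of length less than $m$ can be extended by one vertex in at least $s-m$ ways. A chain is determined by its hole and its sequence of colors.

We need the following fact, which is close to Rabern's Lonely Path Lemma \cite{Lonely}.
\begin{itemize}
\item[$(*)$] Let $u_0\cdots u_n$ and $u'_0\cdots u'_n$ be chains with $u_0\ne u'_0$ and $u_n=u'_n$, and let $0\le j<n$. If $c_i=c'_i$ for $i>j$ and $\{c_1,\dots,c_j\}\cap\{c'_1,\dots,c'_j\}=\emptyset$, then $u_j$ and $u'_j$ are adjacent.
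\end{itemize}
If not, shift both chains. A common vertex has the same index $i>j$ in both, so this is well defined. Two distinct vertices that receive the same color either are $u_j,u'_j$ or had the same color before. Hence the new coloring is proper. It has one hole fewer, a contradiction.

By $(*)$ with $j=0$, at most $\omega\le q$ chains with a given color sequence end at a given vertex. So among the chains of length $j\ge1$ ending at $z$, at most $q^{j-1}$ start at a given hole, and at most $(j-1)q^{j-1}$ use a given color other than $\phi(z)$. For $j<m$, call $z$ \emph{$j$-rich} if more than $2m^2q^{j-1}$ chains of length $j$ end at $z$. In that case one of them avoids any given hole and any $m$ given colors other than $\phi(z)$.

Now count the chains of length $m$ ending at a vertex $v$. Only $O(q^{m-1})$ of them have a vertex $u_j$, with $0<j<m$, that is not $j$-rich. Suppose two of the others agree in $c_{j+1},\dots,c_m$ and differ in $c_j$. By richness we can replace their initial segments of length $j$, one after the other, so that $(*)$ applies. Thus $u_j$ and $u'_j$ are adjacent. It follows that $c_{j+1},\dots,c_m$ leave at most $\omega$ possibilities for $c_j$. So at most $\omega^m+O(q^{m-1})$ chains of length $m$ end at $v$.

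From each hole grow a random chain of length $m$, choosing each extension uniformly. The expected number of these that end at $v$ is at most
\[\frac{\omega^m+O(q^{m-1})}{(s-m)^m}\le\frac\eta5+o(1).\]
At most $(2q)^j$ chains of length $j$ end at any vertex. So the expected number of random chains through a given vertex is $O(1)$, and the expected number whose shift gives it a specified color is $O(1/q)$.

Let each hole independently choose its random chain with probability $\rho$, and stay put otherwise. Two chosen chains conflict if they meet, or if their shifts give the same color to adjacent vertices. The conflict probabilities at a hole sum to at most $C_0\rho^2$, with $C_0$ depending only on $\eps$ and $m$. Chains without conflicts can all be shifted at once. The resulting number of holes in a closed neighborhood is a load with expectation at most
\[(1-\rho)D+\rho(2q+1)(\eta/5+o(1))\le(1-\rho/2)D.\]
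Apply Lemma \ref{Choice} with $\theta=2C_0\rho^2$ for a small constant $\rho$. All these loads become less than $D$, contrary to the choice of $\phi$.
\end{proof}

\section{Pairing}
Fix $0<\eps\le1/10$, let $q$ be large, and let $p\in\IN$ satisfy $2p+3\le q$. Put
\[h=q-p-\eps q,\qquad\delta=\eps^2/100,\qquad\ell=\lambda^2,\qquad M=\lambda^4,\qquad\beta=\lambda^7.\]
All estimates depend only on $\eps$. Colorings use colors from $[q]$. A vertex is \emph{high} if its degree exceeds $q$ and \emph{low} otherwise. A clique is \emph{large} if it has at least $(1-\delta)q$ vertices. A \emph{fork} consists of a clique $Z$ with $|Z|\ge q-4\beta$ and three further vertices $x,y_1,y_2$ joined to $Z$, where $x$ is adjacent to neither $y_1$ nor $y_2$.

In a partial coloring, a vertex \emph{sees a repeat} if two of its neighbors have the same color.

\begin{lem}\label{Extend}
Take a partial coloring of a graph with maximum degree at most $q+p$, and a vertex set $Q$. Let $K$ be the set of uncolored low vertices of $Q$ adjacent to all other vertices of $Q$. Suppose that $|K|>p$ or that $Q-K$ is already colored. If some $v\in K$ sees a repeat or has an uncolored neighbor outside $Q$, then the coloring extends to $Q$.
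\end{lem}
\begin{proof}
Greedily color what remains of $Q-K$, then $K-v$, then $v$.
\end{proof}

The set $S$ in the next theorem will come from contracting forks.

\begin{thm}\label{Pair}
Let $G$ be a graph with $\Delta(G)\le q+p$, $\omega(G)\le q$ and no fork. Let $S$ be a set of vertices of degree at most $q+8\beta$, none of which lies in a large clique. If every clique has at most $h$ high vertices outside $S$, then $\chi(G)\le q$.
\end{thm}
\begin{proof}
The hypotheses pass to induced subgraphs, so suppose that $G$ is vertex critical with $\chi(G)=q+1$. Low vertices have degree exactly $q$. We may assume that all vertices of $S$ are high. Every large clique has at least $p+(\eps-\delta)q$ low vertices.

\step{Step 1: Gadgets.}
By Gallai's theorem \cite{Gallai}, each block of the subgraph induced by the low vertices is a clique or an odd cycle. Call a block \emph{big} if it is a clique on at least $\delta q$ vertices. Root each component of this subgraph at a vertex. The \emph{top} of a block $K$ is its vertex nearest the root, and $K^\circ$ is the rest of $K$. The sets $K^\circ$ are disjoint. If $K_1\ne K_2$ and $u\in K_1^\circ$ is adjacent to $v\in K_2^\circ$, then $u$ is the top of $K_2$ or $v$ is the top of $K_1$.

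A big block $K$ is \emph{dense} if it contains all the low vertices of some maximal clique $Z$ with $|Z|\ge q-M$. Fix such a $Z$ for each dense block.

\begin{claim}\label{BothHigh}
Suppose $x\notin Z$ has at least $p+\eps q/3$ neighbors in $Z$, one of them low. If $y\in Z-N(x)$, then $x$ and $y$ are both high.
\end{claim}
Otherwise color $G-Z-x$. Together $x$ and $y$ have at most $2q+p-(p+\eps q/3)-(q-M-1)<q$ colored neighbors. Color them alike and apply Lemma \ref{Extend} to $Z$. This contradiction proves the claim.

In particular $K\subseteq Z$. The \emph{gadget} $Q$ of $K$ consists of $Z$ and all vertices with fewer than $\beta$ nonneighbors in $Z$. Write $K_Q=K$ and $Z_Q=Z$. By Claim \ref{BothHigh}, $K_Q$ is the set of low vertices of $Q$, and each of them is adjacent to the rest of $Q$. As there is no fork, each vertex of $Q$ misses at most one other.

We have $|Q|\le q$. Indeed, if $|Q|=q+1$, then $Q$ has two nonadjacent vertices, each with at most $p+1$ neighbors outside $Q$. Since $2p+2<q$, we can color $G-Q$, color these two alike, and apply Lemma \ref{Extend}. Hence:
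\begin{itemize}
\item[(G)] Each vertex of $Q$ has at most $p+M+2$ neighbors outside $Q$. Each vertex of $K_Q$ has exactly $q+1-|Q|$ of them, a number between $1$ and $M+1$.
\end{itemize}
By (G), the gadgets are disjoint and $K_Q$ meets no other big block. Let $W$ be the set of vertices in no gadget and in no $K^\circ$ with $K$ big.

\step{Step 2: Samples.}
Put $\ell_0=\lceil(p/q+3\eps/4)\ell\rceil$. In each gadget $Q$ we choose $\ell$ \emph{samples}. Of these, $\ell_0$ are called \emph{pins} and lie in $K_Q^\circ$. Let $X_Q$ be the set of vertices outside $Q$ adjacent to a pin of $Q$. We arrange the following.
\begin{itemize}
\item[(S1)] Let $A$ be a gadget not containing $z$, or the union of all such gadgets. Then $z$ is adjacent to at most $(1+\delta)\ell d_A(z)/q+4\lambda$ samples in $A$.
\item[(S2)] Each $X_Q$ contains at most one sample.
\end{itemize}

Set aside $\lceil\ell_0q/\ell\rceil$ vertices of $K_Q^\circ$. Split the rest of $Q$ evenly into $\ell-\ell_0$ parts and choose a random sample from each. Call $y\notin Q$ \emph{heavy} for $Q$ if $d_{K_Q}(y)\ge q/\ell$. Two samples conflict if they are heavy for the same gadget. A vertex is heavy for at most $2\ell$ gadgets, and at most $\ell(M+1)$ vertices are heavy for a gadget. So the conflict probabilities at a part sum to $o(1)$. For each $Q$, the sum of $\ell d_{K_Q}(y)/q$ over the samples $y\notin Q$ that are not heavy for $Q$ is a load with expectation $o(1)$. Apply Lemma \ref{Choice} with $\theta=\delta/4$ to these loads and to the counts in (S1).

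The samples outside $Q$ that are not heavy for $Q$ now have $O(\lambda q/\ell)=o(q)$ neighbors in $K_Q$. Remove these neighbors from the vertices set aside, split the remainder evenly into $\ell_0$ parts, and choose a random pin from each. Apply Lemma \ref{Choice} to the counts in (S1) again. All parts have size $(1+o(1))q/\ell$, so (S1) and (S2) hold.

Each vertex lies in $O(\ell)$ sets $X_Q$. No $X_Q$ meets $K^\circ$ for a big block $K$. In particular, pins of different gadgets are nonadjacent. Also (S1) gives:
\begin{itemize}
\item[(S3)] If at most three vertices outside $Q$ together dominate its pins, then they send at least $p+\eps q/2$ edges to $Q$.
\end{itemize}

\step{Step 3: Units.}
A vertex $x\in X_Q$ \emph{covers} $Q$ if it is adjacent to all pins of $Q$. Otherwise fix a pin $\pi(x,Q)$ of $Q$ that $x$ misses. A \emph{hub} is a vertex that covers some gadget. By (S3) and (G), a hub lies in $W$, covers $O(1)$ gadgets, and has at most $q-\eps q/2$ neighbors outside the gadgets. If $X_Q$ contains a hub, assign $Q$ to one such hub. Otherwise call $Q$ \emph{free}; then $|X_Q|\ge2$.

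Let $B$ be a single hub, or a pair of vertices outside the gadgets. We say that $B$ \emph{claims} the gadgets assigned to its hubs and the free gadgets with $X_Q=B$. A \emph{unit} with base $B$ is an independent set $U$ consisting of $B$ and one vertex from each claimed gadget, such that
\begin{itemize}
\item $\pi(x,Q)\in U$ whenever $Q$ is assigned to $x\in B$ and not covered by $x$;
\item $X_Q\not\subseteq U$ for each free gadget $Q$ not claimed by $B$.
\end{itemize}
A unit has $O(\ell)$ pins and, by (S3), $O(1)$ other vertices. If it is monochromatic, then a pin of each claimed gadget sees a repeat.

\begin{claim}\label{HubUnit}
Each hub $x$ is the base of a random unit $U_x$ that contains any given non-pin other than $x$ with probability $O(1/\beta)$. If $x$ has at least $p+\eps q/2$ neighbors outside the gadgets, this probability is $O(1/q)$.
\end{claim}
Let $Q_1,\dots,Q_t$ be the gadgets assigned to $x$ and covered by $x$. Put $B_i=Z_{Q_i}-N(x)$. Then $|B_i|\ge\max\{\beta,q-M-d_{Q_i}(x)\}$, and $B_i$ consists of high vertices by Claim \ref{BothHigh}. We must choose a vertex from each $B_i$, avoiding the $O(\ell M)=o(\beta)$ neighbors there of the pins prescribed for $U_x$. If $t\le1$, choose uniformly. If $t\ge2$, we show that a choice giving a unit exists after any $\delta q$ vertices are deleted from each $B_i$. This yields $\delta q/2$ disjoint choices, and we take one uniformly. Keep the name $B_i$ for the reduced sets.

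Let $t=2$. Then $|B_1\cup B_2|\ge q-p-3\delta q>h$, so there is a nonedge $y_1y_2$ between $B_1$ and $B_2$. We are done unless every such nonedge equals some $X_Q$. In that case each vertex has $O(\ell)$ nonneighbors in $B_1\cup B_2$. By (G), $y_1$ and $y_2$ then send at most $2p-(q-p-3\delta q)+o(q)\le p+4\delta q$ edges out of $Q_1\cup Q_2$, contrary to (S3).

Let $t\ge3$. By (S3), $d_{Q_i}(x)\le q+p-(t-1)(p+\eps q/2)$. So we may shrink the $B_i$ to a common size $n\ge(t-2)p+\eps q/2$. Join vertices of different $B_i$ if they are adjacent in $G$ or lie in a common $X_Q$. This graph has maximum degree at most $p+o(q)$, and we need an independent transversal. Haxell's theorem \cite{Haxell} gives one whenever the parts have size at least twice the maximum degree, which settles $t\ge4$.

For $t=3$ it suffices that the maximum degree is less than $n$, a result of Graver (see \cite{BES}). To see this, let $a$ be the least number of neighbors that a vertex has in another part, say $a=d_{B_2}(y_1)$ with $y_1\in B_1$. A nonneighbor $y_3\in B_3$ of $y_1$ has at least $a$ neighbors in $B_1$, and so fewer than $n-a$ in $B_2$. Thus some $y_2\in B_2$ misses both. This proves the claim.

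\medskip
Call a pair \emph{good} if it is the base of a unit. A big block $K$ that is not dense is \emph{loose} if some vertex of $K^\circ$ is the top of another big block or has at least $\ell$ neighbors in gadgets. Otherwise it is \emph{tight}. Let $S_1=\{v\in S: d_W(v)\ge(1-\delta/2)q\}$.

\begin{claim}\label{GoodPairs}
\textup{(a)} If $K$ is tight and $v\in K^\circ$, then $N(v)\cap(W\cup K^\circ)$ contains at least $M/4$ disjoint good pairs.
\textup{(b)} If $v\in S_1$, then $N(v)\cap W$ contains at least $\delta q/8$ disjoint good pairs.
\end{claim}
Suppose not, and delete a maximal family of disjoint good pairs. The remaining set $A$ has no good pair. We have $|A|\ge q-1-\ell-M/2$ in case (a), and $|A|\ge(1-3\delta/4)q$ in both cases.

We first bound the number $n$ of hubs in $A$. Take their units $U_x$ independently, let $\sigma$ bound their probabilities in Claim \ref{HubUnit}, and put $U_z=\{z\}$ for the other $z\in A$. Let $x\in A$ be a hub and $z\in A-x$ a nonneighbor of $x$. Suppose $X_Q\subseteq U_x\cup U_z$ with $Q$ free. Then $X_Q$ has size $O(1)$, meets $U_z$, and contains a non-pin of $U_x-x$. So the probability that such a $Q$ exists is $O(\ell/\beta)$. As $U_x\cup U_z$ is never a unit,
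\begin{equation}\label{edge}
\Pr(\text{some edge joins $U_x$ and $U_z$})\ge1/2.
\end{equation}
Each $U_z$ sends $O(q)$ edges to gadgets not assigned to $z$, and $O(\ell)$ of these end at pins. So the expected number of edges from $U_z$ to $\bigcup_{x\ne z}(U_x-x)$ is $O(\ell+q\sigma)$. Each hub has at least $\eps q/4$ nonneighbors in $A$. Summing \eqref{edge} over all the pairs gives
\begin{equation}\label{hubs}
n=O(\ell+q\sigma)=o(q).
\end{equation}

Let $A'$ be the set of non-hubs in $A$. We show that $A'$ is a clique. Each nonedge in $A'$ equals $X_Q$ for a free gadget $Q$. So each vertex of $A'$ has $O(\ell)$ nonneighbors in $A'$, and at most $p+\delta q$ neighbors outside $A'$. Take a nonedge $zz'$. By (S3) its gadget $Q$ is unique. The pin $\pi(z,Q)$ has only one neighbor outside $Q$, so $|Q|=q$.

If $d_Q(z)\ge p+2$, color $G-Q-z$. Then $z$ and $\pi(z,Q)$ have at most $q-1$ colored neighbors together, so we can color them alike and apply Lemma \ref{Extend}. Hence $d_Q(z)\le p+1$, and likewise for $z'$. Since $2p+2<q$, some $y\in Q$ misses both. For each such $y$, the set $\{z,z',y\}$ is not a unit, so $y\in X_{Q'}\subseteq\{z,z',y\}$ for some free $Q'$. As $X_{Q'}$ contains $z$ or $z'$, there are only $O(\ell)$ such $y$. Thus $z$ and $z'$ send at least $q-O(\ell)$ edges to $Q$, and hence at most $3\delta q$ to $Q'$. Since $d_{Q'}(y)\le p+M+2$, this contradicts (S3).

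So $A'+v$ is a large clique, which is impossible in case (b). In case (a), its low vertices lie in a big block containing $v$. This block is $K$, since $K$ is tight. Hence $|A\cap K^\circ|\ge p+\eps q/2$. Each $z\in K^\circ$ has fewer than $\ell$ neighbors in gadgets, none of them pins, so it has a neighbor in $U_x-x$ with probability $O(\ell/\beta)$. By \eqref{edge}, every hub in $A$ is adjacent to all of $A\cap K^\circ$. So we may take $\sigma=O(1/q)$, and \eqref{hubs} gives $n=O(\ell)$. Now $|A'|\ge q-M$ and $K$ is dense. This contradiction proves the claim.

\step{Step 4: Selecting units.}
Make each vertex of $S_1$ an \emph{anchor} independently with probability $20\beta/(\delta q)$. We can arrange that every vertex is adjacent to $O(\beta)$ anchors, and to at least $10\beta$ if it has at least $\delta q$ neighbors in $S_1$. Indeed, each condition fails with probability $e^{-\Omega(\beta)}$ by Chernoff's bound and depends on $O(q^2)$ others, so the local lemma applies.

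For each good pair fix a unit with that base, called its \emph{pair unit}. Make the following independent choices, with pairs drawn uniformly from the families in Claim \ref{GoodPairs}.
\begin{itemize}
\item Each hub $x$ chooses $U_x$.
\item Each tight block $K$ chooses a uniform $v\in K^\circ$ and then one pair unit for $v$.
\item Each anchor makes $10\beta$ separate choices of a pair unit.
\end{itemize}
A pair unit \emph{uses} all its non-pins, and $U_x$ uses its non-pins other than $x$. The expected number of chosen pairs containing a vertex $z$ is at most
\[\sum_{K\text{ tight}}\frac{d_{K^\circ}(z)}{|K^\circ|}\cdot\frac4M+O(\beta^2/q)=O(1/M).\]
A pair unit meets a gadget $Q$ only if its base contains the hub of $Q$ or equals $X_Q$. So every vertex is used $O(1/M)$ times in expectation.

For each free $Q$ fix $N_Q\subseteq X_Q$ of size $\min\{\lambda,|X_Q|\}$. Two choices conflict if their bases are intersecting pairs, or if their units meet the same $N_Q$. The conflict probabilities at a choice sum to $O(\ell\lambda/M)=o(1)$. Apply Lemma \ref{Choice}, scaling the loads by a constant. We get an outcome without conflicts in which, for every vertex $z$:
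\begin{itemize}
\item[(U)] If $N$ is $N(z)$, or the set of anchors in $N(z)$, or the set of gadget vertices in $N(z)$, then $O(|N|/M+\lambda)$ vertices of $N$ are used.
\end{itemize}
Discard $U_x$ if $x$ lies in a chosen pair. The remaining units are \emph{selected}. They are disjoint, and no two claim the same gadget.

Call a gadget \emph{open} if no selected unit claims it. An open gadget $Q$ is free. At most one selected unit meets $N_Q$, and that unit has $O(1)$ non-pins and does not contain $X_Q$. So we can fix $x_Q\in N_Q$ lying in no selected unit. For $z\in W$ in no selected unit, define the independent set
\[V_z=\{z\}\cup\{\pi(z,Q): Q\text{ open},\ x_Q=z\}.\]

\step{Step 5: Coloring most of $W$.}
A vertex of $S$ is \emph{postponed} if it is an anchor, lies outside $S_1$, or has at least $\delta q$ neighbors in $S_1$. Obtain $F$ from $G[W]$ by deleting the postponed vertices and the vertices of selected units. Then $\omega(F)\le h+2\delta q+1$.

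Put $g=\lfloor(1-\delta)q/\ell\rfloor$ and $q'=g\ell$. A \emph{reservation} gives each sample $y$ of each open gadget a set $\gamma(y)$ of $g$ colors. We require that the sets in each gadget partition $[q']$ and that adjacent samples get disjoint sets. By (S1), if a vertex has $d$ neighbors in gadgets not containing it, then those neighbors reserve at most $d+o(q)$ colors. For $z\in V(F)$, let $L_\gamma(z)$ be the set of colors in $[q']$ reserved by no neighbor of $z$.

\begin{claim}\label{Hall}
Fix a partial coloring of $F$ and a reservation on some open gadgets other than $Q$. Permit at each sample of the open gadget $Q$ the colors of $[q']$ neither used nor reserved on its neighbors, except that one color may be withheld from all non-pins. If every color is permitted at some sample, then the reservation extends to $Q$ with permitted colors.
\end{claim}
We check Hall's condition for each set of samples. By (G), every sample has at least $q'-p-o(q)\ge(\ell-\ell_0)g$ permitted colors. This handles sets with no pin. By (S2), a pin loses at most $g+M+1\le2g$ colors. This handles the other sets of size at most $\ell-2$. By (S1), (S2) and (G), at least two pins have no neighbor that is a sample outside $Q$. Each of them loses at most $M+1\le g$ colors, which handles sets of size $\ell-1$. The hypothesis handles the full set. This proves the claim.

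With $F$ uncolored, those two pins permit every color. So a reservation can be built one gadget at a time. Choose a reservation $\gamma$ for which a maximum partial $L_\gamma$-coloring of $F$ is as large as possible. Let $z$ be a hole in any such coloring. Call a color \emph{exceptional} if, for some open $Q$ with a sample adjacent to $z$,
\begin{itemize}
\item it appears on $X_Q\cap V(F)$; or
\item it is reserved by a sample $x\in X_Q$ such that $\{x,z\}$ dominates the pins of $Q$.
\end{itemize}
There are $O(\ell^2M)$ colors of the first kind. The second kind requires $d_Q(z)\ge\eps q/3$, by (S3) and (G), so there are $O(g)$ of them. Thus $o(q)$ colors are exceptional.

Every other color $c\in[q']$ appears on a neighbor of $z$ in $F$. If not, give $c$ to $z$. Then use Claim \ref{Hall} to redefine $\gamma$, one gadget at a time, on each open gadget with a sample adjacent to $z$, withholding $c$ from non-pins. Each color other than $c$ is permitted where it is currently reserved. For $c$, take a pin missed by $z$, and if possible also by the sample in $X_Q$. Such a pin exists as $z$ is not a hub. It permits $c$, because $c$ is not exceptional and no non-pin ever acquires $c$. We obtain a larger coloring, contrary to the choice of $\gamma$.

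Give each color a weight equal to its number of appearances on the neighbors of $z$ in $F$, plus one if it is not in $L_\gamma(z)$. The total weight is at most $q+p+o(q)$. Hence at least $2q'-q-p-o(q)\ge q-p-3\delta q$ nonexceptional colors have weight one. These lie in $L_\gamma(z)$ and appear exactly once. Their number exceeds $\omega(F)+\eps q/2$, so Theorem \ref{Spread} applies for every fixed $\eta$.

We need a bound on the holes next to vertices outside $F$ as well. For this, define $D$ in the proof of Theorem \ref{Spread} using the sets $N_G[v]\cap V(F)$ for all $v\in V(G)$. The proof uses only that these sets have size at most $2q+1$ and that each vertex lies in at most $2q+1$ of them. We obtain a partial $L_\gamma$-coloring of $F$ in which every vertex of $G$ is adjacent to $o(q)$ holes.

Now, as long as some open gadget $Q$ has no colored vertex while $x_Q$ has a color $c$, give $c$ to the sample of $Q$ that reserves it. The coloring stays proper, and a pin of $Q$ adjacent to $x_Q$ sees a repeat. We have no further use for $\gamma$.

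\step{Step 6: Coloring the units.}
We first give each selected $U_x$ a color from $[q']$. This may create monochromatic edges, and we \emph{mark} one end of each. Each $U_x$ has edges to $O(q)$ other selected units. By Lov\'asz's theorem \cite{Lovasz}, a graph of maximum degree $d$ splits into $j$ parts, each inducing maximum degree at most $d/j$. So we can treat the $U_x$ in $O(1)$ rounds, with each unit having edges to at most $\eps q/100$ others in its round.

In its round, $U_x$ avoids the following colors:
\begin{itemize}
\item those on neighbors of $x$ in $W$, at most $q-\eps q/2$ in number;
\item those on gadget vertices adjacent to $U_x$, of which there are $o(q)$ by (S1) and (U);
\item those appearing more than $C_1$ times on the neighbors of $U_x$ in $W$, at most $\eps q/8$ in number for a suitable constant $C_1$.
\end{itemize}
At least $\eps q/4$ colors remain. Choose one uniformly, and mark the at most $C_1$ neighbors of $U_x$ that already have it. Two units of the round conflict if an edge joins them and they choose the same color. The conflict probabilities at a unit sum to at most $1/25$. A vertex can be marked by $U_x$ only if it has a neighbor in $U_x-x$. So by (S1) and (U) it is marked $o(1)$ times in expectation. By Lemma \ref{Choice}, we can complete each round without conflicts, marking $o(q)$ neighbors of each vertex.

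Now consider the selected pair units, the selected $U_x$ with $x$ marked, and the sets $V_z$ with $z\in V(F)$ marked or uncolored. These independent sets are disjoint. Every vertex has $o(q)$ neighbors in their union, and a pin in the union has at most $M+1$. So each set has edges to $o(q)$ others. Greedily give each set one color from $[q]-[q']$, overwriting any earlier colors. The coloring is now proper, and every selected unit is monochromatic.

\step{Step 7: Finishing.}
For each uncolored postponed vertex $z$, give $V_z$ one color, treating the anchors last. The pins of $V_z$ have $O(\ell M)=o(\beta)$ colored neighbors. If $z\notin S_1$, then $z$ has at most $(1-\delta/2)q+o(q)$ colored neighbors. If $z\in S_1$ is not an anchor, then by (U) it is adjacent to at least $9\beta$ uncolored anchors. If $z$ is an anchor, then its neighborhood contains $10\beta$ disjoint monochromatic pairs. As $d(z)\le q+8\beta$, a color is available in each case. All of $W$ is now colored.

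Next color $K^\circ$ for the big blocks $K$ that are not dense, working away from the roots. If $K$ is tight, its chosen vertex is uncolored and sees a repeat. If $K$ is loose, then $K^\circ$ is uncolored, and one of its vertices has an uncolored neighbor in a later block or, by (S1) and (U), in a gadget. So Lemma \ref{Extend} applies.

Only the gadgets remain, and each has at most two colored vertices. In each claimed gadget an uncolored pin sees a repeat. The same holds for each open gadget $Q$ with $x_Q$ colored, by Step 5 or by the definition of $V_z$. Any other gadget $Q$ has no colored vertex, and $x_Q$ is an uncolored vertex of another gadget. Draw an arrow from $Q$ to that gadget.

As long as some unfinished gadget receives no arrow from an unfinished gadget, finish it by Lemma \ref{Extend}. The gadgets left over form disjoint directed cycles. On such a cycle pick $Q$ and color $x_Q$ and $\pi(x_Q,Q)$ alike. This is possible, since they have at most $p+2M+3$ colored neighbors. Then follow the cycle from the gadget containing $x_Q$ around to $Q$, applying Lemma \ref{Extend} to each gadget. We have colored $G$ with $q$ colors, a contradiction.
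\end{proof}

\section{Coloring}
We first allow forks.

\begin{thm}\label{Linear}
Fix $0<\eps\le1/10$, let $q$ be large and let $p\in\IN$ satisfy $2p+3\le q$. Suppose $\Delta(G)\le q+p$ and $\omega(G)\le q$. If every clique of $G$ has at most $q-p-\eps q$ vertices of degree greater than $q$, then $\chi(G)\le q$.
\end{thm}
\begin{proof}
Use the notation of Section 3. Take a counterexample $G$ with the fewest vertices, and a maximal family of disjoint forks in it. In each fork \emph{keep} one of $y_1,y_2$ at random and \emph{drop} the other. By Lemma \ref{Choice} with $\theta=1/10$, we may assume that a vertex with $d$ dropped neighbors in forks not containing it has at most $2d+6\lambda$ kept neighbors in those forks.

In each fork identify $x$ with the kept vertex and delete the rest. Call the resulting graph $G'$, and let $S$ be the set of identified vertices. These have degree at most $2p+8\beta\le\min\{q+p,q+8\beta\}$, and no other degree has grown. By Lemma \ref{Extend}, a $q$-coloring of $G'$ would give one of $G$. If no large clique of $G'$ meets $S$, then $\omega(G')\le q$, and $G'$ has no fork by maximality. Theorem \ref{Pair} then colors $G'$.

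So some clique $Y$ of $G'$ with $|Y|=\lceil(1-\delta)q\rceil$ has $t\ge1$ vertices in $S$. Let $Y'$ consist of the vertices of $Y$ that are in $S$ or are low in $G$. Then $|Y-Y'|\le h$. Count edges in $G$, ignoring those inside a fork. Each member of $Y'$ has at most $q+8\beta$ edges. So it has at most $\delta q+o(q)$ edges to dropped vertices, and hence at most $3\delta q$ to kept vertices. On the other hand, the kept vertex of each member of $Y\cap S$ sends at least $|Y|-1-(p+4\beta)-h\ge\eps q/2$ edges to $Y'$. Therefore $t\le6\delta q/\eps$.

Thus $Q=Y-S$ is a clique of $G$ with $|Q|\ge(1-\eps/4)q$. It is disjoint from the chosen forks, and it is dominated by $x$ and the kept vertex, say $y_1$, of one of them. Each of $x,y_1$ has at most $p+4\beta$ neighbors in $Q$, and so misses more than $h$ of its vertices. Hence $Q$ has a low vertex $u$ missed by $y_1$ and a low vertex $v$ missed by $x$. Note that $v$ is adjacent to $y_1$.

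Delete $Q$ and this fork from $G$, and color the rest. Each of $x,y_1$ has at most $2p+8\beta-|Q|\le\eps q/3$ colored neighbors. Also $u$ has at most $\eps q/3$, and $y_2$ has at most $p+4\beta$. So we can color $x$ and $y_2$ alike, and then $y_1$ and $u$ alike. Lemma \ref{Extend} finishes both the fork and $Q$, a contradiction.
\end{proof}

To replace the error $\eps q$ by $\eps p$, we remove independent sets that meet all the relevant cliques, following \cite{Hitting}. We use a lemma of Hajnal and Kostochka, also proved there. If $\omega(G)>\frac23(\Delta(G)+1)$, then the maximum cliques in any component of their intersection graph have at least $2\omega(G)-\Delta(G)-1$ common vertices. We call these common sets the \emph{cores} of $G$. They are pairwise disjoint.

\begin{thm}\label{Main}
For every $\eps>0$ there is $C$ such that the following holds for all $p\in\IN$. If $G$ is a noncomplete vertex critical graph with $\chi(G)\ge\Delta(G)+1-p$ and $\chi(G)\ge2p+4$, then
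\[\omega(\HH(G))\ge\chi(G)-(1+\eps)p-C.\]
\end{thm}
\begin{proof}
Assume $\eps\le1$. Choose $C\ge2$ so that Theorem \ref{Linear} holds with $\eps/46$ for all $q\ge C-1$. Fix $p$ and an integer $t\ge(1+\eps)p+C-1$. We prove the following by induction on $q\ge\max\{t,2p+3\}$.
\begin{quote}
If $\Delta(G)\le q+p$, $\omega(G)\le q$, and the subgraph $H$ induced by the vertices of degree greater than $q$ has $\omega(H)\le q-t$, then $\chi(G)\le q$.
\end{quote}
A counterexample to the theorem would violate this with $q=\chi(G)-1$ and $t=q-\omega(\HH(G))$.

If $q\le23t$, then $t-p\ge\eps t/2\ge\eps q/46$, and Theorem \ref{Linear} applies. Let $q>23t$. Take the cores of $G$ if $\omega(G)=q$, and the cores of $H$ if $\omega(H)=q-t$. As $p+1\le t$, each has at least $q-3t$ vertices. Two cores that meet lie in one closed neighborhood, so they share at least $q-7t>q/2$ vertices. Hence each core meets at most one other.

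Replace each pair of meeting cores by their intersection. We obtain disjoint cliques of size at least $q-7t\ge16t$, whose vertices have at most $8t$ neighbors outside their own clique. Haxell's theorem gives an independent set meeting them all. Extend it to a maximal independent set $I$. Every vertex of $G-I$ has lost a neighbor, so $G-I$ satisfies the hypotheses with $q-1$ in place of $q$. Hence $\chi(G)\le\chi(G-I)+1\le q$.
\end{proof}

Let $f(k,p)$ be the minimum of $\omega(\HH(G))$ over the noncomplete vertex critical graphs $G$ with $\chi(G)=k\ge\Delta(G)+1-p$.

\begin{cor}\label{Sharp}
If $4\le k\le2p+3$, then $f(k,p)=1$. If $k\ge2p+4$, then $f(k,p)=k-p+o(p)$ as $p\to\infty$, uniformly in $k$.
\end{cor}
\begin{proof}
The graph $O_k$ is vertex critical with chromatic number $k$ and maximum degree $k-1+\lceil\frac{k-3}2\rceil$, and $\HH(O_k)$ consists of two nonadjacent vertices. With Brooks' theorem this gives the first statement.

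In the second, the lower bound is Theorem \ref{Main}. For the upper bound we use a standard construction (compare \cite{Reed98}). Erd\H{o}s \cite{Erdos} showed that there is a graph $R$ on $2p+1$ vertices with no independent triple and with $\omega(R)=O(\sqrt p\log p)$. The join of $R$ and $K_{k-p-1}$ has $k+p$ vertices, chromatic number at least $k$, and clique number $k-p+o(p)<k$. Take a vertex critical induced subgraph with chromatic number $k$.
\end{proof}

When the chromatic number is large, the constant $C$ can be replaced by $1$.

\begin{cor}
For every $\eps>0$ there is $k_0$ such that $f(k,p)\ge k-(1+\eps)p-1$ whenever $k\ge\max\{k_0,2p+4\}$.
\end{cor}
\begin{proof}
Theorem \ref{Main} with $\eps/2$ handles all but boundedly many $p$. For the others, Theorem \ref{MRthm} shows that any graph $G$ in the definition of $f(k,p)$ has at most $k+p$ vertices. Write $G$ as the join of vertex critical graphs $G_1,\dots,G_t$ with connected complements, where $G_1\ne K_1$. Gallai \cite{Gallai} proved that such graphs satisfy $|G_i|\ge2\chi(G_i)-1$, so $t\ge k-p$. Every vertex outside $G_1$ has degree at least $|G_1|+k-\chi(G_1)-1\ge k$. So one vertex from each of $G_2,\dots,G_t$ gives a clique of size at least $k-p-1$ in $\HH(G)$.
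\end{proof}

We have not been able to remove the term $\eps p$. Doing so for all $k$ would prove Reed's conjecture for every graph with $\chi\ge\frac23\Delta+2$.

\begin{question}
Is $f(k,p)\ge k-p-1$ whenever $k\ge2p+4$? For $p=2$, the join of $K_{k-3}$ and a $5$-cycle attains this value.
\end{question}

\begin{thebibliography}{99}
\bibitem{BES} B. Bollob\'as, P. Erd\H{o}s and E. Szemer\'edi, \emph{On complete subgraphs of $r$-chromatic graphs}, Discrete Math. 13 (1975).
\bibitem{Brooks} R. L. Brooks, \emph{On colouring the nodes of a network}, Proc. Cambridge Philos. Soc. 37 (1941).
\bibitem{Catlin} P. A. Catlin, \emph{Another bound on the chromatic number of a graph}, Discrete Math. 24 (1978).
\bibitem{CR} D. W. Cranston and L. Rabern, \emph{Graphs with $\chi=\Delta$ have big cliques}, SIAM J. Discrete Math. 29 (2015).
\bibitem{Erdos} P. Erd\H{o}s, \emph{Graph theory and probability II}, Canad. J. Math. 13 (1961).
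\bibitem{Gallai} T. Gallai, \emph{Kritische Graphen I, II}, Publ. Math. Inst. Hungar. Acad. Sci. 8 (1963).
\bibitem{Haxell} P. E. Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. 10 (2001).
\bibitem{HJK} E. Hurley, R. de Joannis de Verclos and R. J. Kang, \emph{An improved procedure for colouring graphs of bounded local density}, arXiv:2007.07874.
\bibitem{KK} H. A. Kierstead and A. V. Kostochka, \emph{Ore-type versions of Brooks' theorem}, J. Combin. Theory Ser. B 99 (2009).
\bibitem{KRS} A. V. Kostochka, L. Rabern and M. Stiebitz, \emph{Graphs with chromatic number close to maximum degree}, Discrete Math. 312 (2012).
\bibitem{Lovasz} L. Lov\'asz, \emph{On decomposition of graphs}, Studia Sci. Math. Hungar. 1 (1966).
\bibitem{MR} M. Molloy and B. Reed, \emph{Colouring graphs when the number of colours is almost the maximum degree}, J. Combin. Theory Ser. B 109 (2014).
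\bibitem{Mozhan} N. N. Mozhan, \emph{Chromatic number of graphs with a density that does not exceed two-thirds of the maximal degree}, Metody Diskretn. Anal. 39 (1983).
\bibitem{Lonely} L. Rabern, \emph{Coloring and the lonely graph}, arXiv preprint (2007).
\bibitem{Hitting} L. Rabern, \emph{On hitting all maximum cliques with an independent set}, arXiv:0907.3705.
\bibitem{Rabern} L. Rabern, \emph{Partitioning and coloring with degree constraints}, arXiv:1202.5855.
\bibitem{Reed98} B. Reed, \emph{$\omega$, $\Delta$, and $\chi$}, J. Graph Theory 27 (1998).
\bibitem{Reed99} B. Reed, \emph{A strengthening of Brooks' theorem}, J. Combin. Theory Ser. B 76 (1999).
\bibitem{Rosenfeld} M. Rosenfeld, \emph{Another approach to non-repetitive colorings of graphs of bounded degree}, Electron. J. Combin. 27 (2020).
\bibitem{Wang} H. Wang, \emph{A proof of the Borodin--Kostochka conjecture}, arXiv:2612.33470.
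\end{thebibliography}
\end{document}
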